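\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bC}{\mathbb C}\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}\newcommand{\sG}{\mathsf G}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Imm}{Im}
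\DeclareMathOperator*{\holim}{holim}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[A subquotient theorem and Dirac cohomology]{A subquotient theorem and Dirac cohomology for generalized Harish-Chandra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B10, 17B55, 22E47}

\begin{abstract}
Let $\fg$ be a complex reductive Lie algebra and $\fk$ an arbitrary algebraic reductive subalgebra. We prove that every simple $(\fg,\fk)$-module with finite multiplicities is a subquotient of a module cohomologically induced from a cuspidal module of a Levi subalgebra. The Levi subalgebra is unique up to conjugacy, and the category of such modules of finite length decomposes accordingly. The Gelfand-Kirillov dimension of a cuspidal module is the dimension of $\fk$ modulo the center of $\fg$. This extends Fernando's theorem on weight modules to all reductive pairs, with no condition on minimal $\fk$-types or infinitesimal characters. As an application, a simple admissible module with nonzero Dirac cohomology occurs in the fundamental series.
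\end{abstract}

\maketitle

\section{Introduction}

Harish-Chandra reduced the study of irreducible representations of a real reductive group to that of modules over its complexified Lie algebra $\fg$ which decompose with finite multiplicities under a symmetric subalgebra $\fk$. The same condition makes sense for any $\fk$ which is reductive in $\fg$. The modules satisfying it are called admissible $(\fg,\fk)$-modules, or generalized Harish-Chandra modules. Their structure is understood in two classical cases. When $\fk$ is symmetric, the Vogan-Zuckerman classification obtains every simple module by cohomological induction from a principal series of a Levi subalgebra \cite{V}. When $\fk$ is a Cartan subalgebra, Fernando \cite{F} showed that every simple module comes by parabolic induction from a cuspidal one, and that cuspidal modules are so small that they exist only in types $A$ and $C$. Mathieu's classification of simple weight modules \cite{Ma} rests on this reduction.

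Much less is known for general $\fk$. Penkov and Zuckerman \cite{PZ1} constructed the fundamental series by cohomological induction from finite-dimensional modules. They proved that it contains every simple admissible module whose minimal $\fk$-type is generic. For $\fk\simeq\mathfrak{sl}(2)$ the genericity bound was lowered in \cite{PZ2}, and above that bound an equivalence of categories was proved in \cite{PSZ}. Petukhov \cite{Pe} showed that all simple admissible modules are holonomic. The classification of the modules with non-generic minimal $\fk$-type is described in \cite{PZ3} as the main open problem of the theory.

The first aim of this paper is to prove the analogue of Fernando's theorem for every pair $(\fg,\fk)$. A rational semisimple element of $\fk$ defines a parabolic subalgebra $\fq=\fl\oplus\fu$ of $\fg$. We call a module cuspidal if its $\fu$-homology vanishes for all such $\fq\ne\fg$. We show that every simple admissible module is a subquotient of a module cohomologically induced from a simple cuspidal $(\fl,\fl\cap\fk)$-module. The conjugacy class of $\fl$ is unique, and modules attached to different classes have no extensions (Theorem \ref{main}). We also show that a simple cuspidal module is Cohen-Macaulay of Gelfand-Kirillov dimension $n=\dim\operatorname{ad}_\fg\fk$, so that its annihilator belongs to a nilpotent orbit of dimension exactly $2n$ (Theorem \ref{cusp}). This is a severe restriction. For instance, if $\fk\simeq\mathfrak{sl}(2)$ and $\fg$ is simple of rank at least $4$, there are no cuspidal modules, and every simple admissible module occurs in the fundamental series. Like Fernando's theorem, ours is a reduction theorem. We do not list the cuspidal modules or compute the composition series of the induced modules.

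The second aim concerns Dirac cohomology, which was introduced by Vogan for symmetric pairs (see \cite{HP}) and extends to other pairs by means of Kostant's cubic Dirac operator \cite{Ko}. Huang and Xiao \cite{HX} deduced from Fernando's theorem that a simple admissible weight module with nonzero Dirac cohomology is a highest weight module. We prove the corresponding statement for arbitrary $\fk$: a simple admissible module with nonzero Dirac cohomology occurs in the fundamental series (Theorem \ref{dirac}).

Our method is to compare the homological dual of a module with its contragredient. The difference between them is supported on the boundary of a compactification of a group $K$ with Lie algebra $\fk$, and the boundary contributes only induced modules. The idea of making such a comparison on a compactification is due to Bernstein, Bezrukavnikov and Kazhdan \cite{BBK} in the case of $p$-adic groups. Gaitsgory and Yom Din \cite{GY} studied the composite of the two dualities for Harish-Chandra modules. The degeneration of the diagonal in $\fg\oplus\fg$ which we use is modelled on the wonderful compactification, as in \cite{BG}. We were also guided by Van den Bergh's work on local cohomology along the nullcone \cite{VdB}, and by the use of homological shifts of duality functors in \cite{BL}.

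Section 2 collects what we need about admissible modules and cohomological induction. Section 3 constructs the comparison morphism, and Section 4 shows that it is invertible exactly on cuspidal modules. Section 5 treats the homology and Ext groups of induced modules. The subquotient theorem is proved in Section 6 and applied to Dirac cohomology in Section 7.

\section{Admissible modules and cohomological induction}

Let $\fg$ be a reductive Lie algebra over $\bC$ of dimension $d$, and put $U=U(\fg)$. Right $U$-modules are turned into left modules by the antipode. Denote by $\cD(U)$ the unbounded derived category of $U$-modules, and by $\delta(M)$ the Gelfand-Kirillov dimension of $M$, with $\delta(0)=-\infty$.

For a complex $N$ of modules over a Lie algebra $\fa$, let $C(\fa;N)$ be the total Chevalley-Eilenberg complex $\bigwedge\fa\otimes N$, with $\bigwedge^j\fa$ in cohomological degree $-j$. The complex
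\[
\pr{N}{N'}:=C(\fg;N\otimes N')
\]
computes $N\otimes^L_UN'$. Shapiro's lemma gives $\pr{N}{U\otimes_{U(\fa)}W}\simeq C(\fa;N\otimes W)$ for $\fa\subset\fg$. If $\fa\subset\fb$, the Hochschild-Serre filtration of $C(\fb;N)$ has quotients $C(\fa;\bigwedge^j(\fb/\fa)\otimes N)[j]$. This yields the following.

\begin{lemma}\label{hs}
If $\fa\subset\fb$ acts nilpotently on $\fb$ and $C(\fa;N)$ is exact, then $C(\fb;N)$ is exact.
\end{lemma}

\subsection{Admissible modules}
A \emph{pair} $(\fg,K)$ consists of a connected reductive complex algebraic group $K$, an embedding of its Lie algebra $\fk$ in $\fg$, and a rational action $\Ad$ of $K$ on $\fg$ integrating the adjoint action of $\fk$. A \emph{weak $(\fg,K)$-module} is a $\fg$-module $N$ with a rational $K$-action such that $\fg\otimes N\to N$ is equivariant. It is a \emph{$(\fg,K)$-module} if the two actions of $\fk$ agree, and it is \emph{admissible} if, in addition, its $K$-multiplicities are finite. Let $\cM(\fg,K)$ be the category of finitely generated admissible $(\fg,K)$-modules. We write $M^\vee$ for the $K$-finite dual of $M$.

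\begin{remark}\label{twist}
This setting covers every simple admissible $(\fg,\fk)$-module $M$ for an algebraic reductive subalgebra $\fk$. Indeed, choose a character $\lambda$ of $\fk$ whose restriction to the center of $\fk$ is a weight of $M$. Replace $\fg$ by $\fg\oplus\bC c$, where $c$ acts on $M$ by $1$, and replace $\fk$ by $\{y-\lambda(y)c\mid y\in\fk\}$. The weights of the center of $\fk$ on $M$ then lie in the lattice generated by its weights on $\fg$. So the action of $\fk$ integrates to the product of a torus and a simply connected group.
\end{remark}

\begin{prop}\label{pet}
\begin{itemize}
\item[(i)] A finitely generated $(\fg,K)$-module is admissible if and only if its associated variety lies in the nullcone of $K$ in $\fg^*$.
\item[(ii)] Every module in $\cM(\fg,K)$ has finite length.
\item[(iii)] Let $M\in\cM(\fg,K)$ be simple, and let $\mathbb O$ be the nilpotent orbit dense in the associated variety of its annihilator. Then $\delta(M)=\frac12\dim\mathbb O$. In particular, $\delta(M^\vee)=\delta(M)$.
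\end{itemize}
\end{prop}

\begin{proof}
These results are due to Petukhov \cite{Pe}. Statement (i) holds because the isotypic components of $\operatorname{gr}M$ are finitely generated over $S(\fg)^K$. The center of $U$ preserves the isotypic components of $M$, so for (ii) and (iii) we may assume that $M$ has an infinitesimal character, and then pass to $[\fg,\fg]$. By \cite[Theorem 1]{Pe} the localization of $M$ on the flag variety is holonomic, which gives (ii). By \cite[Theorem 2]{Pe} the associated variety of $M$ meets each nilpotent orbit in an isotropic subvariety. Hence $2\delta(M)\le\dim\mathbb O$. The reverse inequality is Gabber's theorem \cite[Theorem 9.11]{KL}.
\end{proof}

A cocharacter $\gamma$ of $K$ defines a grading of $\fg$. Let $\fl_\gamma$, $\fu_\gamma$ and $\bar\fu_\gamma$ be the sums of the components of zero, positive and negative degree. Put $\fq_\gamma=\fl_\gamma\oplus\fu_\gamma$ and $\bar\fq_\gamma=\fq_{-\gamma}$. We say that $\gamma$ is \emph{proper} if $\fu_\gamma\neq0$. Let $K_\gamma$ be the centralizer of $\gamma$ in $K$, and let $P_\gamma\subset K$ be the parabolic subgroup with Lie algebra $\fq_\gamma\cap\fk$. Then $(\fl_\gamma,K_\gamma)$ is again a pair.

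\begin{lemma}\label{uadm}
If $E$ is an admissible $(\fg,K)$-module, then $H_j(\fu_\gamma,E)$ is an admissible $(\fl_\gamma,K_\gamma)$-module.
\end{lemma}

\begin{proof}
By the Hochschild-Serre filtration, it is a $K_\gamma$-subquotient of $H_*(\fu_\gamma\cap\fk,E)\otimes\bigwedge(\fu_\gamma/\fu_\gamma\cap\fk)$. By Kostant's theorem, a given $K_\gamma$-type occurs in the $(\fu_\gamma\cap\fk)$-homology of at most one $K$-type.
\end{proof}

We call $M\in\cM(\fg,K)$ \emph{cuspidal} if $H_*(\fu_\gamma,M)=0$ for every proper $\gamma$. By Poincar\'e duality one may use cohomology instead. For simple weight modules this is the usual notion, by Fernando's theorem and \cite[\S3]{HX}. A \emph{cuspidal datum} $(\gamma,V)$ consists of a cocharacter $\gamma$ of $K$, possibly trivial, and a simple cuspidal module $V\in\cM(\fl_\gamma,K_\gamma)$.

\subsection{Dual modules}
The algebra $U$ is Noetherian of global dimension $d$. So complexes with bounded and finitely generated cohomology are perfect, and
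\[
A^\dagger:=\RHom_U(A,U)
\]
is a duality on them. For such $A$ we have $\RHom_U(A,N)\simeq\pr{N}{A^\dagger}$.

Put $e^j(M)=\Ext^j_U(M,U)$ for a nonzero finitely generated module $M$. We use the following standard facts \cite[Chapter 2]{Bj}. A module is called pure if all its nonzero submodules have the same Gelfand-Kirillov dimension.
\begin{itemize}
\item[(a)] The associated variety of $e^j(M)$ is contained in that of $M$ and has dimension at most $d-j$.
\item[(b)] The least $j$ with $e^j(M)\ne0$ is $j_0=d-\delta(M)$, and $e^{j_0}(M)$ is pure of dimension $\delta(M)$.
\item[(c)] If $M$ is pure, then $\delta(e^j(M))<d-j$ for $j>j_0$, and $M$ embeds in $e^{j_0}e^{j_0}(M)$ with cokernel of dimension less than $\delta(M)$.
\end{itemize}

An \emph{admissible complex} is a bounded complex of $(\fg,K)$-modules whose cohomology lies in $\cM(\fg,K)$. If $A$ is one, so is its termwise dual $A^\vee$, and $A\to A^{\vee\vee}$ is a quasi-isomorphism.

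\begin{lemma}\label{dagger}
\begin{itemize}
\item[(i)] If $A$ is an admissible complex, then $A^\dagger$ is isomorphic in $\cD(U)$ to an admissible complex.
\item[(ii)] If $M\in\cM(\fg,K)$ is simple, then $e^{d-\delta(M)}(M)$ has a simple submodule with quotient of dimension less than $\delta(M)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Resolve $A$ by a bounded above complex $P$ of modules $U\otimes_{U(\fk)}F$, where the $F$ are finite-dimensional $K$-modules. On such a module $e^j$ vanishes unless $j=\dim\fk$, when it gives $U\otimes_{U(\fk)}F^*$. Hence $A^\dagger\simeq e^{\dim\fk}(P)[-\dim\fk]$, a complex of $(\fg,K)$-modules. Its cohomology is bounded and finitely generated, and it is admissible by (a) and Proposition \ref{pet}(i). It remains to truncate.

(ii) Consider modules in $\cM(\fg,K)$ of dimension at most $\delta(M)$. By (a) and (b), the functor $e^{j_0}$ is exact on them up to modules of smaller dimension, and it does not decrease the number of composition factors of dimension $\delta(M)$. By (c), the module $e^{j_0}(M)$ has exactly one such factor. Since $e^{j_0}(M)$ is pure, this factor is its socle.
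\end{proof}

\begin{lemma}\label{contra}
Let $W$ be a bounded complex of $(\fg,K)$-modules, and let $N$ be a bounded complex of $(\fg,P_\gamma)$-modules for some $\gamma$. Then $\RHom_U(N,W^\vee)\simeq\pr{N}{W}^*$.
\end{lemma}

\begin{proof}
The right side is $\RHom_U(N,W^*)$. So we must show that $\RHom_U(N,W^*/W^\vee)=0$. We may assume that $W$ is a module and, after taking a resolution, that $N=U\otimes_{U(\fq_\gamma\cap\fk)}F$ for a finite-dimensional $P_\gamma$-module $F$. By Kostant's theorem, $H^*(\fq_\gamma\cap\fk,F^*\otimes F')=0$ for all but finitely many $K$-types $F'$. Now $W^*/W^\vee$ is the product of the isotypic components of $W^\vee$ modulo their direct sum. Therefore $H^*(\fq_\gamma\cap\fk,F^*\otimes W^*/W^\vee)=0$.
\end{proof}

\subsection{Cohomological induction}
We recall the Bernstein functor in an explicit form; see \cite[Chapters I, II]{KV} and \cite{MP}. For a $\fg$-module $N$, view $\cO(K)\otimes N$ as a space of functions $f:K\to N$. It has commuting actions of $\fg$ and $\fk$:
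\[
(x\cdot f)(k)=(\Ad(k^{-1})x)f(k),\qquad
(y*f)(k)=\tfrac{d}{dt}f(k\exp ty)\big|_{t=0}+yf(k).
\]
Using the second action, put
\[
\cZ(N):=C(\fk;\cO(K)\otimes N).
\]
This is a complex of weak $(\fg,K)$-modules, with $K$ acting by left translation. The same definition applies to complexes $N$.

\begin{lemma}\label{zuck}
Let $N$ and $N'$ be complexes of $\fg$-modules.
\begin{itemize}
\item[(i)] $\cZ(N)$ is isomorphic in $\cD(U)$ to a complex of $(\fg,K)$-modules.
\item[(ii)] $\pr{\cZ(N)}{N'}\simeq\pr{N}{\cZ(N')}$.
\item[(iii)] If $N$ is a complex of $(\fg,K)$-modules, then $\cZ(N)\simeq H_*(\fk)\otimes N$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\cO(K)\otimes U$ is free over $U(\fk)$, the complex $\cZ(U)$ has cohomology only in degree zero. This cohomology is the Hecke algebra $R=R(\fg,K)$ of \cite[Chapter I]{KV}, and so $\cZ(N)\simeq R\otimes_U^LN$. The bimodule $R$ is a $(\fg,K)$-module on each side, and its transpose anti-automorphism interchanges the two sides. This gives (i) and (ii). For (iii), replace $f$ by the function $k\mapsto kf(k)$. Then $\fg$ acts only on $N$ and $\fk$ acts only on $\cO(K)$, and $H_*(\fk,\cO(K))=H_*(\fk)$.
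\end{proof}

For an $\fl_\gamma$-module $V$, let $\fu_\gamma$ act on it by zero and put $M_\gamma(V)=U\otimes_{U(\fq_\gamma)}V$. The derived Bernstein functors from $(\fg,K_\gamma)$-modules to $(\fg,K)$-modules are $\Pi_i(N)=H_i(\fk,K_\gamma;\cO(K)\otimes N)$. For $V\in\cM(\fl_\gamma,K_\gamma)$, set
\[
\cL_i(\gamma,V):=\Pi_i(M_\gamma(V)),\qquad J(\gamma,V):=\cZ(M_\gamma(V)).
\]
The $\cL_i(\gamma,V)$ are the modules \emph{cohomologically induced} from $V$, without normalization.

\begin{lemma}\label{ind}
The modules $\cL_i(\gamma,V)$ lie in $\cM(\fg,K)$. The complex $J(\gamma,V)$ is isomorphic to an admissible complex, and its cohomology has the same set of composition factors as $\bigoplus_i\cL_i(\gamma,V)$.
\end{lemma}

\begin{proof}
The module $N=M_\gamma(V)\simeq U(\bar\fu_\gamma)\otimes V$ has finite $K_\gamma$-multiplicities. The multiplicity space of a $K$-type $F$ in $\Pi_i(N)$ is $H_i(\fk,K_\gamma;F^*\otimes N)$, so $\Pi_i(N)$ is admissible. Also, $N$ is a finitely generated $(\fg,P_\gamma)$-module. It therefore has a resolution by modules $U\otimes_{U(\fq_\gamma\cap\fk)}F$, with $F$ a finite-dimensional $P_\gamma$-module. By induction in stages,
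\[
\Pi_i(U\otimes_{U(\fq_\gamma\cap\fk)}F)\simeq U\otimes_{U(\fk)}\Pi_i(U(\fk)\otimes_{U(\fq_\gamma\cap\fk)}F),
\]
and the last factor is finite-dimensional by the Borel-Weil-Bott theorem. Thus $\Pi_i(N)$ is finitely generated.

The Hochschild-Serre spectral sequence for the reductive subalgebra $\fl_\gamma\cap\fk$ of $\fk$ reads
\[
E^2_{i,j}=\Pi_i(N)\otimes H_j(\fl_\gamma\cap\fk)\ \Rightarrow\ H^{-i-j}(\cZ(N)).
\]
If a simple module occurs in $\Pi_i(N)$ with $i$ minimal, then its occurrence in $E^2_{i,0}$ survives. Together with Lemma \ref{zuck}(i), this proves the remaining statements.
\end{proof}

\begin{example}\label{fund}
Let $T$ be a maximal torus of $K$ and $\gamma$ a generic cocharacter of $T$. Then $K_\gamma=T$, and $\fl_\gamma$ is the centralizer $\fl_0$ of $T$ in $\fg$. All modules in $\cM(\fl_0,T)$ are finite-dimensional and cuspidal. The modules $\cL_i(\gamma,V)$ with $V$ simple form the \emph{fundamental series}. The modules bearing this name in \cite{PZ1} are their contragredients.
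\end{example}

\section{Comparison of the two dualities}

In this section, we construct a morphism which compares $A^\dagger$ with $A^\vee$. Put
\[
n:=\dim\Ad_\fg(K),\qquad \bS A:=(A^\vee)^\dagger[d-n]
\]
for an admissible complex $A$. The morphism will have the form $\eta_A:\bS A\to A$. We begin with a lemma on equivariant complexes.

\begin{lemma}\label{orbit}
Let an algebraic group $H$ act on a variety $Y$ with finitely many orbits. Let $\cC$ be a complex of flat $H$-equivariant quasi-coherent sheaves on $Y$ whose fiber at one point of each orbit is exact. Then $\cC\otimes\cF$ is exact for every quasi-coherent sheaf $\cF$.
\end{lemma}

\begin{proof}
The pullback of $\cC$ along an orbit map $H\to Hy$ is the tensor product of $\cO_H$ with the fiber at $y$. Every scheme-theoretic point of $Y$ lies in an orbit, so $\cC\otimes\kappa$ is exact for every residue field $\kappa$ of $Y$.

Now work on an affine open set $\operatorname{Spec}B$. Call a $B$-module good if its tensor product with $\cC$ is exact. Good modules are closed under direct limits, and by flatness they have the two-out-of-three property in short exact sequences. So it suffices to show that $B/I$ is good for each prime $I$. By Noetherian induction we may assume this for all larger primes. Then $\kappa(I)/(B/I)$ is good. Since $\kappa(I)$ is good, so is $B/I$.
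\end{proof}

\subsection{A bundle of Lie algebras}
The kernel of $\Ad_\fg$ is central in $K$. Choose a connected normal subgroup $K_0$ of $K$ such that $K_0\to\Ad_\fg(K)$ is an isogeny. Then $\dim K_0=n$, and every nontrivial cocharacter of $K_0$ is proper. Every $\fq_\gamma$ is defined by a cocharacter of $K_0$. A module in $\cM(\fg,K)$ has finite $K_0$-multiplicities, since the kernel of $\Ad_\fg$ acts on it through finitely many characters.

Let $K_0\times K_0$ act on $K_0$ by $(k_1,k_2)k=k_1kk_2^{-1}$. The map
\[
k\mapsto\fs_k:=\{(\Ad(k)y,y)\mid y\in\fg\}
\]
from $K_0$ to the Grassmannian of $\fg\oplus\fg$ is equivariant. Choose a smooth projective equivariant compactification $j:K_0\hookrightarrow X$ to which this map extends. One is obtained by taking the closure of the graph over any projective equivariant compactification and resolving singularities equivariantly. We get an equivariant bundle of Lie subalgebras
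\[
\fs\subset\cO_X\otimes(\fg\oplus\fg).
\]
Since $K_0$ is affine, its complement $Y=X\setminus K_0$ is a divisor.

Every point of $X$ is the limit of a point of $K_0(\bC((t)))$. By the Cartan-Iwahori decomposition, such a point has the form $a(t)\gamma(t)b(t)$, where $a,b\in K_0(\bC[[t]])$ and $\gamma$ is a cocharacter of a fixed maximal torus. So every orbit in $Y$ contains a point
\[
x_\gamma=\lim_{t\to0}\gamma(t)
\]
with $\gamma$ proper. These points lie in the closure of the torus, which has finitely many torus orbits. Hence $X$ has finitely many orbits.

Extend $\gamma$ to a map $\bar\gamma:\mathbb A^1\to X$. Let $y$ run over a homogeneous basis of $\fg$, and let $a$ denote the degree of $y$. Then the sections
\begin{equation}\label{frame}
(t^ay,y)\quad(a\ge0),\qquad (y,t^{-a}y)\quad(a<0)
\end{equation}
form a frame of $\bar\gamma^*\fs$. In particular, the fiber of $\fs$ at $x_\gamma$ is
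\begin{equation}\label{fiber}
\fs_{x_\gamma}=(\bar\fu_\gamma\oplus\fu_\gamma)+\{(y,y)\mid y\in\fl_\gamma\}.
\end{equation}

\subsection{The comparison morphism}
Throughout this subsection, $K_0$-invariants refer to the second factor of $K_0\times K_0$.

We first fix a functorial complex for sheaf cohomology. Embed $X$ equivariantly in a projective space. Let $\widetilde X$ be the variety of pairs consisting of a point of $X$ and a hyperplane not containing it. It is affine, and $\pi:\widetilde X\to X$ is a bundle of affine spaces. So the relative de Rham complex $\pi_*\Omega^\bullet_{\widetilde X/X}$ is a bounded, flat and locally split resolution of $\cO_X$. For an equivariant quasi-coherent sheaf $\cF$, put
\[
\sG(\cF):=\Gamma(X,\pi_*\Omega^\bullet_{\widetilde X/X}\otimes\cF)^{K_0}.
\]
The functor $\sG$ is exact, and $H^i(\sG(\cF))=H^i(X,\cF)^{K_0}$. We apply it to complexes by taking total complexes.

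Let $N$ be any complex of $\fg$-modules and $A$ an admissible complex. Let the first summand of $\fg\oplus\fg$ act on $N$ and the second on $A$. The fiberwise Chevalley-Eilenberg complex
\[
\cC=\cC(N,A):=\textstyle\bigwedge\fs\otimes N\otimes A
\]
has an $\cO_X$-linear differential and is equivariant for the second factor $K_0$. Define
\[
\Phi(N,A):=\holim_{m\ge0}\ \sG(\cC(-mY)).
\]
Evaluation at $1\in K_0$ identifies $\Gamma(K_0,\cC)^{K_0}$ with $\pr{N}{A}$. Since $K_0$ is affine, we obtain a morphism
\begin{equation}\label{eta}
\Phi(N,A)\longrightarrow\sG(\cC)\longrightarrow\sG(j_*j^*\cC)\simeq\pr{N}{A}.
\end{equation}

\begin{prop}\label{serre}
There is a chain of quasi-isomorphisms, natural in $N$, between $\Phi(N,A)$ and $\RHom_U(A^\vee,N)[d-n]$.
\end{prop}

\begin{proof}
Trivialize the canonical bundle $\omega$ of $X$ over $K_0$ by an invariant volume form, and put
\[
B_m=\Gamma\big(X,\textstyle\bigwedge\fs^*\otimes\omega(mY)\otimes A^\vee\big)^{K_0}.
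\]
Evaluation at $1$ identifies the increasing union of the $B_m$ with $\bigwedge\fg^*\otimes A^\vee$. Hence the spaces $\Theta_m=\Hom_\bC(B_m,N)$ form a tower of surjections with limit $C(\fg;\Hom_\bC(A^\vee,N))$. The Chevalley-Eilenberg differential is assembled from the bracket of $\fs$ and the two projections $\fs\to\cO_X\otimes\fg$. These maps are $\cO_X$-linear, equivariant and regular on $X$. So they preserve the order of poles, and the differential descends to each $\Theta_m$. By Poincar\'e duality for the unimodular Lie algebra $\fg$,
\[
\holim\Theta_m\simeq C(\fg;\Hom_\bC(A^\vee,N))\simeq\RHom_U(A^\vee,N)[d].
\]

Since $\dim X=n$, the subfunctor $\tau_{\le n}\sG$ is quasi-isomorphic to $\sG$ on sheaves, and it maps to $H^n(X,-)^{K_0}[-n]$. Apply it to each term of $\cC(-mY)$ and compose with the Serre duality pairing. Because this pairing is natural for $\cO_X$-linear maps, we get a map of towers of complexes
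\[
(\tau_{\le n}\sG)(\cC(-mY))\longrightarrow\Theta_m[-n].
\]
We claim that it induces a quasi-isomorphism on homotopy limits.

Filter both sides by exterior degree. This reduces the claim to the same statement with $\bigwedge\fs$ replaced by one bundle $\cV=\bigwedge^p\fs$, and with the Chevalley-Eilenberg differential omitted. As a complex of $K$-modules, $A$ is homotopy equivalent to its cohomology. So we may replace it by a single module $E$ with finite $K_0$-multiplicities. The spaces
\[
H^i(X,\cV(-mY)\otimes E)^{K_0}\quad\text{and}\quad H^{n-i}(X,\cV^*\otimes\omega(mY)\otimes E^\vee)^{K_0}
\]
are then finite-dimensional and dual to each other, and $N$ enters both sides only as a tensor factor. For $i=n$, this duality says that our map is bijective on the corresponding cohomology. For $i<n$, the direct limit of the second spaces is zero because $K_0$ is affine. So the first spaces form a pro-zero tower. It remains pro-zero after tensoring with $N$, and contributes nothing to the homotopy limit.
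\end{proof}

Take $N=U$. Right multiplication acts on all the complexes above, and $\pr{U}{A}\simeq A$. Thus (\ref{eta}) and Proposition \ref{serre} define a morphism in $\cD(U)$,
\[
\eta_A:\bS A\longrightarrow A.
\]
For general $N$, naturality gives a map $\Phi(U,A)\otimes_U^LN\to\Phi(N,A)$ compatible with (\ref{eta}). It is an isomorphism by Proposition \ref{serre}, since $A^\vee$ is perfect. Consequently \emph{the morphism \textup{(\ref{eta})} is $\pr{N}{\eta_A}$ for every $N$.}

\begin{prop}\label{boundary}
Let $N$ be a complex of weak $(\fg,K)$-modules and $A$ an admissible complex. Suppose that
\[
\pr{N}{M_{-\gamma}(H_p(\fu_\gamma,H^i(A)))}
\]
is exact for all $p$, $i$ and all proper $\gamma$. Then $\pr{N}{\eta_A}$ is an isomorphism.
\end{prop}

\begin{proof}
The action of $K$ on $N$ makes $\cC$ equivariant for both factors of $K_0\times K_0$. By (\ref{fiber}), its fiber at $x_\gamma$ is $C(\bar\fq_\gamma;N\otimes C(\fu_\gamma;A))$, where $\bar\fq_\gamma$ acts on $C(\fu_\gamma;A)$ through $\fl_\gamma$. This is exact by the hypothesis and Shapiro's lemma. By Lemma \ref{orbit}, the complex $\cC\otimes\cF$ is exact for every quasi-coherent $\cO_Y$-module $\cF$. Hence $\cC(mY)\to\cC((m+1)Y)$ is a quasi-isomorphism for every integer $m$. The case $m<0$ shows that the first arrow in (\ref{eta}) is a quasi-isomorphism. The case $m\ge0$ does the same for the second arrow, because $j_*j^*\cC$ is the union of the $\cC(mY)$.
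\end{proof}

\section{Cuspidal modules}

In this section, we show that $\eta_M$ detects whether a simple module $M$ is cuspidal.

\subsection{The size of a cuspidal module}

\begin{prop}\label{etaiso}
A module $E\in\cM(\fg,K)$ is cuspidal if and only if $\eta_E$ is an isomorphism.
\end{prop}

\begin{proof}
Suppose that $E$ is cuspidal, and let $Q$ be the cone of $\eta_E$. Proposition \ref{boundary} with $N=\cZ(U)$ and Lemma \ref{zuck}(ii) give $\cZ(Q)\simeq0$. The cohomology of $Q$ is bounded and of finite length, with composition factors in $\cM(\fg,K)$. If $Q\not\simeq0$, let $H^i(Q)$ be its top cohomology and $E'$ a simple quotient of it. The functor $\cZ=R\otimes^L_U-$ is right $t$-exact, so $H^i(\cZ(Q))$ maps onto $H^0(\cZ(E'))=E'$. This is a contradiction.

Conversely, suppose that $\eta_E$ is an isomorphism. Let $\gamma$ be a nontrivial cocharacter of $K_0$, and put $h=d\gamma(1)\in\fk$. For an integer $r$, let $\bC_r$ be the character of $\bC h\oplus\fu_\gamma$ on which $h$ acts by $r$. Put
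\[
N=U\otimes_{U(\bC h\oplus\fu_\gamma)}\bC_r.
\]
Then $h$ acts semisimply on $N$ with integer eigenvalues at most $r$. We claim that (\ref{eta}) is zero on cohomology for this $N$ and $A=E$.

For every $m\ge0$, this map factors through the cohomology of $\sG(\cC(-mY))$, and from there it is given by restriction to the point $1\in X$. We may restrict first along $\bar\gamma:\mathbb A^1\to X$, which is equivariant for the subgroup $\gamma(\bC^*)$ of the second factor. Since $\mathbb A^1$ is affine, every class in the image is represented by a cycle in $\pr{N}{E}$ which is the value at $t=1$ of a $\bC^*$-invariant section of $\bar\gamma^*(\cC(-mY))$. As $x_\gamma\in Y$, this section vanishes to order at least $m$ at $t=0$ when viewed as a section of $\bar\gamma^*\cC$.

Consider a chain $y_1\wedge\dots\wedge y_p\otimes v\otimes w$, where $y_i\in\fg$ has degree $a_i$, $v\in N$, and $w\in E$ has $h$-eigenvalue $b$. Its invariant extension is
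\[
(y_1,t^{-a_1}y_1)\wedge\dots\wedge(y_p,t^{-a_p}y_p)\otimes v\otimes t^{-b}w.
\]
In the frame (\ref{frame}) this has order $-b-\sum_i\max(a_i,0)$. If the order is at least $m$, then $b+\sum_ia_i\le-m$. So for $m>r$ our cycle is a sum of eigenvectors of $h$ with negative eigenvalues. The action of $h$ on $\pr{N}{E}=C(\fg;N\otimes E)$ is homotopic to zero. Hence the cycle is a boundary, which proves the claim.

Since $\pr{N}{\eta_E}$ is also an isomorphism, the complex $\pr{N}{E}\simeq C(\bC h\oplus\fu_\gamma;\bC_r\otimes E)$ is exact. Thus $-r$ is not an eigenvalue of $h$ on $H_*(\fu_\gamma,E)$. As $r$ was arbitrary, $H_*(\fu_\gamma,E)=0$.
\end{proof}

\begin{theorem}\label{cusp}
Let $M\in\cM(\fg,K)$ be simple and cuspidal, and let $n=\dim\Ad_\fg(K)$. Then
\[
\Ext^{d-n}_U(M,U)\simeq M^\vee,\qquad \Ext^j_U(M,U)=0\quad(j\ne d-n).
\]
In particular, $\delta(M)=n$, and the annihilator of $M$ is attached to a nilpotent orbit of dimension $2n$.
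\end{theorem}

\begin{proof}
By Proposition \ref{etaiso}, $(M^\vee)^\dagger\simeq M[n-d]$. Applying $\dagger$ gives $M^\dagger\simeq M^\vee[n-d]$. The last assertion follows from fact (b) and Proposition \ref{pet}(iii).
\end{proof}

\begin{example}
Let $\fg$ be simple. If $\fk$ is a Cartan subalgebra, a cuspidal module requires a nilpotent orbit of dimension $2\operatorname{rank}\fg$. Such orbits exist only in types $A$ and $C$, which is Fernando's restriction. If $\fk$ is symmetric, a cuspidal module requires $2\dim\fk\le\dim\fg-\operatorname{rank}\fg$. This holds only for the split real form.
\end{example}

\subsection{Simple modules which are not cuspidal}

\begin{prop}\label{noncusp}
Let $N$ be a complex of $\fg$-modules such that $\pr{N}{\eta_A}$ is an isomorphism for every admissible complex $A$. Then $\pr{N}{M}$ is exact for every simple $M\in\cM(\fg,K)$ which is not cuspidal.
\end{prop}

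\begin{proof}
Call an object of $\cD(U)$ \emph{small} if its cohomology is bounded and of finite length, and all its composition factors are modules in $\cM(\fg,K)$ of dimension less than $n$.

Let $A$ be a small admissible complex with $H^i(A)=0$ for $i<a$. By Proposition \ref{pet}(iii), $A^\vee$ is small. By facts (a) and (b), $\bS A$ is small and $H^i(\bS A)=0$ for $i<a+1$. Lemma \ref{dagger}(i) allows us to iterate, and we obtain morphisms
\[
\bS^kA\to\dots\to\bS A\to A
\]
which $\pr{N}{-}$ turns into isomorphisms. For large $k$ the composite is zero, since the cohomology of $\bS^kA$ starts in degree at least $a+k$ and $U$ has finite global dimension. So $\pr{N}{A}$ is exact. Applying this to simple modules, we see that $\pr{N}{-}$ kills all small objects.

It now suffices to show that $\eta_M$ factors through a small object, for then $\pr{N}{\eta_M}$ is both zero and invertible. We have $H^i(\bS M)=e^{d-n+i}(M^\vee)$, where $M^\vee$ is simple of dimension $\delta(M)$.

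If $\delta(M)<n$, then $M$ itself is small.

If $\delta(M)>n$, then $\delta(H^i(\bS M))<n-i$ for $i\ge0$ by fact (c). So $\tau_{\ge0}\bS M$ is small, and $\eta_M$ factors through it.

If $\delta(M)=n$, then $H^i(\bS M)$ is zero for $i<0$ and small for $i>0$. By Lemma \ref{dagger}(ii), there is a simple module $M'$ and a morphism $\iota:M'\to\bS M$ with small cone. Suppose that $\eta_M\iota\ne0$. Then $\eta_M\iota$ is an isomorphism of simple modules, so $M'$ is a direct summand of $\bS M$. But $\bS M$ is indecomposable, because $\dagger$ is a duality and $M^\vee$ is simple. Hence $\iota$ and $\eta_M$ are isomorphisms, and $M$ is cuspidal by Proposition \ref{etaiso}, contrary to assumption. Therefore $\eta_M\iota=0$, and $\eta_M$ factors through the cone of $\iota$.
\end{proof}

\section{Homology and Ext groups of induced modules}

In this section, we show that complexes induced from cuspidal data with nonconjugate Levi subalgebras are orthogonal.

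\subsection{Nilpotent homology}
The next proposition extends the vanishing argument used for weight modules in \cite[\S3]{HX}.

\begin{prop}\label{mackey}
Let $(\gamma,V)$ be a cuspidal datum and $\beta$ a cocharacter of $K$. If $\fl_\beta$ contains no $K$-conjugate of $\fl_\gamma$, then $C(\fu_\beta;J(\gamma,V))$ is exact.
\end{prop}

\begin{proof}
Since $J(\gamma,V)$ is a complex of weak $(\fg,K)$-modules, we may conjugate $\beta$ and assume that $\beta$ and $\gamma$ lie in one maximal torus $T$. Put $N=M_\gamma(V)$.

Let $\beta'$ be a conjugate of $\beta$ under the normalizer of $T$. It acts nontrivially on $\fl_\gamma$, so $\fa=\fu_{\beta'}\cap\fl_\gamma$ is nonzero and $H_*(\fa,V)=0$. As an $\fa$-module, $N\simeq U(\bar\fu_\gamma)\otimes V$, and $U(\bar\fu_\gamma)$ is a direct sum of finite-dimensional modules on which $\fa$ acts nilpotently. Hence $H_*(\fa,N)=0$. By Lemma \ref{hs}, $H_*(\fu_{\beta'},N)=0$.

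Now $C(\fu_\beta;\cO(K)\otimes N)$ is a complex of free $\cO(K)$-modules whose fiber at $k$ is $C(\Ad(k^{-1})\fu_\beta;N)$. It is equivariant for $P_\beta\times P_\gamma$, where $P_\beta$ acts on $\fu_\beta$ and by left translation, and $P_\gamma$ acts on $N$ and by right translation. By the Bruhat decomposition, this group has finitely many orbits on $K$, and each meets the normalizer of $T$. So the complex is exact by Lemma \ref{orbit}. Applying $C(\fk;-)$ gives the result.
\end{proof}

\subsection{Ext groups}

\begin{lemma}\label{adj}
Let $A$ be an admissible complex and $V\in\cM(\fl_\gamma,K_\gamma)$.
\begin{itemize}
\item[(i)] If $C(\fu_\gamma;A)$ is exact, then $\RHom_U(J(\gamma,V),A)=0$.
\item[(ii)] If $C(\bar\fu_\gamma;A)$ is exact, then $\RHom_U(A,J(\gamma,V))=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $N=M_\gamma(V)$.

(i) By Lemmas \ref{contra}, \ref{zuck} and \ref{ind},
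\begin{align*}
\RHom_U(\cZ(N),A)&\simeq\pr{\cZ(N)}{A^\vee}^*\simeq\big(H_*(\fk)\otimes\pr{N}{A^\vee}\big)^*\\
&\simeq H^*(\fk)\otimes\RHom_U(N,A).
\end{align*}
The last factor is $\RHom_{U(\fq_\gamma)}(V,A)$. It vanishes because the $\fu_\gamma$-cohomology of $A$ is zero by Poincar\'e duality.

(ii) By Lemmas \ref{dagger}(i) and \ref{zuck},
\[
\RHom_U(A,\cZ(N))\simeq\pr{N}{\cZ(A^\dagger)}\simeq H_*(\fk)\otimes\RHom_U(A,N).
\]
Let $N'$ be the $K_\gamma$-finite dual of $N$. Since $N$ has finite $K_\gamma$-multiplicities, Lemma \ref{contra} for the pair $(\fg,K_\gamma)$ gives $\RHom_U(A,N)\simeq\pr{A}{N'}^*$. The weights of $\gamma$ on $N'$ are bounded below. So $N'$ is a union of $\bar\fu_\gamma$-submodules having finite filtrations with trivial quotients, and $C(\bar\fu_\gamma;A\otimes N')$ is exact. By Lemma \ref{hs}, $\pr{A}{N'}$ is exact.
\end{proof}

\begin{cor}\label{orth}
Let $(\gamma,V)$ and $(\gamma',V')$ be cuspidal data. If $\fl_\gamma$ and $\fl_{\gamma'}$ are not $K$-conjugate, then
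\[
\RHom_U(J(\gamma,V),J(\gamma',V'))=0.
\]
\end{cor}

\begin{proof}
One of the two subalgebras contains no conjugate of the other. If $\fl_\gamma$ contains no conjugate of $\fl_{\gamma'}$, apply Proposition \ref{mackey} to $(\gamma',V')$ with $\beta=\gamma$, and use Lemma \ref{adj}(i). In the other case, apply it to $(\gamma,V)$ with $\beta=-\gamma'$, and use Lemma \ref{adj}(ii).
\end{proof}

\section{The subquotient theorem}

We can now state the main result.

\begin{theorem}\label{main}
Let $(\fg,K)$ be any pair, and let $M$ be a simple admissible $(\fg,K)$-module.
\begin{itemize}
\item[(i)] There is a cuspidal datum $(\gamma,V)$ such that $M$ is a composition factor of $\cL_i(\gamma,V)$ for some $i$.
\item[(ii)] The $K$-conjugacy class of $\fl_\gamma$ in \textup{(i)} depends only on $M$. We call it the type of $M$.
\item[(iii)] If $M'$ is a simple admissible module of a different type, then $\Ext^i_{\fg,K}(M,M')=0$ for all $i$. Thus $\cM(\fg,K)$ is a direct sum of subcategories indexed by types.
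\item[(iv)] $H_*(\fu_\beta,M)=0$ unless $\fl_\beta$ contains a $K$-conjugate of $\fl_\gamma$.
\end{itemize}
\end{theorem}

\subsection{Generation by induced modules}

\begin{lemma}\label{detect}
Let $N$ be a complex of weak $(\fg,K)$-modules. If $\pr{N}{M_\gamma(V)}$ is exact for every cuspidal datum $(\gamma,V)$, then $\pr{N}{E}$ is exact for every $E\in\cM(\fg,K)$.
\end{lemma}

\begin{proof}
We use induction on $\dim\fg$. Let $\gamma$ be proper. Then $N_\gamma=C(\fu_\gamma;N)$ is a complex of weak $(\fl_\gamma,K_\gamma)$-modules, and for any $\fl_\gamma$-module $W$,
\begin{equation}\label{stages}
\pr{N}{M_\gamma(W)}\simeq C(\fq_\gamma;N\otimes W)=C(\fl_\gamma;N_\gamma\otimes W).
\end{equation}
Let $(\beta,V)$ be a cuspidal datum for $(\fl_\gamma,K_\gamma)$. The cocharacters $\beta$ and $\gamma$ commute. For a large integer $r$, the cocharacter $\gamma'=r\gamma+\beta$ satisfies
\[
\fl_{\gamma'}=\fl_\gamma\cap\fl_\beta,\qquad\fq_{\gamma'}=(\fl_\gamma\cap\fq_\beta)\oplus\fu_\gamma.
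\]
So $(\gamma',V)$ is a cuspidal datum for $(\fg,K)$, and $M_{\gamma'}(V)=M_\gamma(W)$ with $W=U(\fl_\gamma)\otimes_{U(\fl_\gamma\cap\fq_\beta)}V$. Thus $N_\gamma$ satisfies the hypothesis of the lemma for $(\fl_\gamma,K_\gamma)$. By induction, (\ref{stages}) is exact for all $W\in\cM(\fl_\gamma,K_\gamma)$. Passing to direct limits, it is exact for all admissible $(\fl_\gamma,K_\gamma)$-modules $W$.

This holds for every proper $\gamma$. By Lemma \ref{uadm} and Proposition \ref{boundary}, $\pr{N}{\eta_A}$ is an isomorphism for every admissible complex $A$. So $\pr{N}{M}$ is exact for simple modules $M$ which are not cuspidal, by Proposition \ref{noncusp}. For simple cuspidal $M$ it is exact by the hypothesis, applied to the trivial cocharacter. The lemma follows since $E$ has finite length.
\end{proof}

A subcategory of $\cD(U)$ is \emph{thick} if it is triangulated and closed under direct summands. We need the following theorem of Neeman \cite[\S\S1--2]{N}. Let $\mathcal G$ be a set of perfect complexes and $A$ a perfect complex. Suppose that $\RHom_U(A,N)=0$ whenever $\RHom_U(G,N)=0$ for all $G\in\mathcal G$. Then $A$ lies in the thick subcategory generated by $\mathcal G$.

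\begin{prop}\label{gen}
Every $E\in\cM(\fg,K)$ lies in the thick subcategory of $\cD(U)$ generated by the complexes $J(\gamma,V)$, where $(\gamma,V)$ runs over the cuspidal data.
\end{prop}

\begin{proof}
These complexes are perfect by Lemma \ref{ind}. Let $N$ be any complex such that
\[
\RHom_U(J(\gamma,V)^\dagger,N)\simeq\pr{N}{J(\gamma,V)}\simeq\pr{\cZ(N)}{M_\gamma(V)}
\]
vanishes for all cuspidal data. By Lemma \ref{detect}, $\pr{\cZ(N)}{E}$ is exact. By Lemma \ref{zuck}, this complex is isomorphic to $H_*(\fk)\otimes\pr{N}{E}$. Hence $\RHom_U(E^\dagger,N)=0$. By Neeman's theorem, $E^\dagger$ lies in the thick subcategory generated by the $J(\gamma,V)^\dagger$. Now apply $\dagger$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The complexes whose cohomology is bounded and of finite length, with composition factors in a given set, form a thick subcategory. By Proposition \ref{gen}, $M$ is therefore a composition factor of the cohomology of some $J(\gamma,V)$ with $(\gamma,V)$ cuspidal. Lemma \ref{ind} gives (i).

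For a conjugacy class $c$ of subalgebras $\fl_\gamma$, let $\cT_c$ be the thick subcategory generated by the $J(\gamma,V)$ with $(\gamma,V)$ cuspidal and $\fl_\gamma\in c$. By Corollary \ref{orth}, there are no nonzero morphisms between $\cT_c$ and $\cT_{c'}$ for $c\ne c'$. So the thick subcategory generated by all of them is their direct sum. It contains $M$, which is indecomposable. Hence $M$ lies in $\cT_c$ for exactly one class $c=c(M)$, and
\begin{equation}\label{extzero}
\Ext^*_U(M,M')=0\quad\text{if }c(M)\ne c(M').
\end{equation}

By (\ref{extzero}), every admissible complex $A$ splits in $\cD(U)$ as $\bigoplus_cA_c$, where all composition factors $M'$ of the cohomology of $A_c$ satisfy $c(M')=c$. In particular $A_c\in\cT_c$. For $A\simeq J(\gamma,V)$ with $(\gamma,V)$ cuspidal, only the summand with $\fl_\gamma\in c$ can be nonzero. By Lemma \ref{ind}, every composition factor $M$ of $\cL_i(\gamma,V)$ has $\fl_\gamma\in c(M)$. This proves (ii) and identifies the type of $M$ with $c(M)$.

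There is a first quadrant spectral sequence
\[
\Ext^p_{\fg,K}(M,M')\otimes H^q(\fk)\ \Rightarrow\ \Ext_U^{p+q}(M,M'),
\]
in which a nonzero term with $q=0$ and $p$ minimal survives. So (iii) follows from (\ref{extzero}). Finally, the complexes $A$ for which $C(\fu_\beta;A)$ is exact form a thick subcategory. Thus (iv) follows from Proposition \ref{mackey}. \qed

\medskip
For $\fk\simeq\mathfrak{sl}(2)$, we obtain a statement which needs none of the bounds on minimal $\fk$-types imposed in \cite{PZ1,PZ2,PSZ}.

\begin{cor}\label{sl2}
Let $\fk\simeq\mathfrak{sl}(2)$ be a subalgebra of $\fg$, and let $M$ be a simple admissible $(\fg,\fk)$-module. If $\delta(M)\neq3$, then $M$ is a composition factor of a fundamental series module. This applies to every such $M$ if $\fg$ is simple and not of type $A_2$, $A_3$, $B_2$, $C_3$ or $G_2$.
\end{cor}

\begin{proof}
Take $K=SL(2,\bC)$. Every nontrivial cocharacter is generic in the sense of Example \ref{fund}. By Theorem \ref{main}, either $M$ is cuspidal or it occurs in the fundamental series. In the first case, Theorem \ref{cusp} shows that $\delta(M)=3$ and that $\fg$ has a nilpotent orbit of dimension $6$. The simple Lie algebras with such an orbit are the five listed.
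\end{proof}

\section{Dirac cohomology of generalized Harish-Chandra modules}

In this section, we assume that $\fg$ carries a nondegenerate invariant symmetric form whose restriction to $\fk$ is nondegenerate. Let $S$ be a spin module for the Clifford algebra of $\fk^\perp$. Kostant's cubic Dirac operator $D(\fg,\fk)$ acts on $M\otimes S$ and commutes with $\fk$. The Dirac cohomology of $M$ is
\[
H_{D(\fg,\fk)}(M)=\Ker D(\fg,\fk)/\big(\Ker D(\fg,\fk)\cap\Imm D(\fg,\fk)\big).
\]
If $M$ is simple, then $D(\fg,\fk)^2$ is a scalar on each $\fk$-isotypic component of $M\otimes S$ \cite{Ko}.

Let $T$, $\gamma$ and $\fl_0$ be as in Example \ref{fund}. Put $\ft=\operatorname{Lie}T$, $\fu=\fu_\gamma$ and $\bar\fu=\bar\fu_\gamma$. The form is nondegenerate on $\ft$ and on $\fl_0$. We use two results of Huang, Pand\v zi\'c and Renard \cite[\S\S2--3]{HPR}. First,
\begin{equation}\label{dstages}
D(\fg,\ft)=D(\fg,\fk)+D_\Delta(\fk,\ft)=D(\fg,\fl_0)+D_\Delta(\fl_0,\ft),
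\end{equation}
where $\Delta$ indicates that $\fk$, respectively $\fl_0$, acts diagonally on $M$ and on the spin module of its orthogonal complement. Second, $D(\fg,\fl_0)=d^++d^-$ on $M\otimes\bigwedge\fu$. Here $d^+$ is the coboundary operator of $\bar\fu$-cohomology and raises the exterior degree by one, while $d^-$ lowers it by one.

\begin{theorem}\label{dirac}
Let $M$ be a simple admissible $(\fg,K)$-module. Then
\[
H_{D(\fg,\fk)}(M)=0
\]
unless $M$ is a composition factor of a fundamental series module.
\end{theorem}

\begin{proof}
Let $S'$ be the $\mathbb Z_2$-graded spin module of $\fk\cap\ft^\perp$. Then $D=D(\fg,\ft)$ acts on $W=M\otimes S\otimes S'$. Suppose that $H_{D(\fg,\fk)}(M)$ contains a $\fk$-type $F$ of highest weight $\tau$, and put $B=\Hom_\fk(F,M\otimes S)$. On $B$ the operator $D(\fg,\fk)$ has square zero and nonzero cohomology.

The subspace $B\otimes F\otimes S'$ is a direct summand of $W$ for the actions of $D$ and $\ft$. Put $\mu=\tau+\rho_\fk$, where $\rho_\fk$ is the half sum of the positive roots of $\fk$. The weight space $(F\otimes S')_\mu$ is a line, so the odd operator $D_\Delta(\fk,\ft)$ vanishes on it. By (\ref{dstages}), $D$ acts on $B\otimes(F\otimes S')_\mu$ as $\pm D(\fg,\fk)$. Since $D^2$ is a scalar on $W_\mu$, it follows that $D^2=0$ on $W_\mu$ and that $D$ has nonzero cohomology there.

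Now write $W=M\otimes\bigwedge\fu\otimes S''$, where $S''$ is a spin module for $\fl_0\cap\ft^\perp$, and grade $W$ by the exterior degree. Then $D=d^++D_\Delta(\fl_0,\ft)+d^-$, with terms of degree $1$, $0$ and $-1$. Suppose that $H^*(\bar\fu,M)=0$, so that $d^+$ is exact. If $w\in W_\mu$ and $Dw=0$, then the top component of $w$ is killed by $d^+$. It therefore equals $d^+w'$ for a homogeneous $w'\in W_\mu$, and $w-Dw'$ is a cycle of lower top degree. By induction, $w\in\Imm D$. This contradicts the previous paragraph.

Hence $H^*(\bar\fu,M)\ne0$, and so $H_*(\bar\fu,M)\neq0$. By Theorem \ref{main}(iv), $\fl_0$ contains a subalgebra belonging to the type of $M$. Every $\fl_\beta$ contains a conjugate of $\fl_0$, so the type of $M$ is the class of $\fl_0$. The result follows from Theorem \ref{main}(i).
\end{proof}

\begin{remark}
The proof that $H^*(\bar\fu,M)\ne0$ does not use the integrability of the action of $\fk$. By Remark \ref{twist}, the theorem therefore holds for all simple admissible $(\fg,\fk)$-modules. When $\fk$ is a Cartan subalgebra, the fundamental series consists of the Verma modules, and we recover the vanishing theorem of \cite{HX}.
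\end{remark}

\end{document}
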